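# One Switch Suffices: Zeno Behaviour and Stability of Elementary Hybrid Programs Are Undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two of the first questions to ask of a hybrid program are whether it exhibits Zeno behaviour and whether it is stable. Neither has an algorithmic answer for arbitrary programs. For the most elementary hybrid systems, which consist of two linear maps and one linear test, Blondel and Tsitsiklis asked in 1999 whether stability is decidable.

We show that it is not, even in a fixed dimension and for continuous systems. There is a number $d$ such that no algorithm can tell, given rationals $a_1,\dots,a_d$, whether all solutions of $u_n=\max(0,\,a_1u_{n-1}+\dots+a_du_{n-d})$ decay exponentially or some solution grows exponentially. In the while-language HybCore this recurrence describes a bouncing ball whose rebound velocity depends linearly on its last $d$ flights. It is therefore undecidable whether such a ball is Zeno, and whether its Zeno time depends continuously on its initial state. The proof rests on a *folding theorem*, which replaces a whole network of switches by a single switch that synchronises itself from an arbitrary initial state.

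## 1 Introduction

***Motivation and context.*** The language HybCore of Goncharov and Neves [8] combines while-loops with differential equations. Its semantics, built on an iteration operator for hybrid computation [7], takes *Zeno behaviour* seriously: a loop may unfold infinitely often in finite time, and that time is part of the meaning of the program. Goncharov and Neves name verification, and in particular the analysis of *stability* under perturbations of the input, as goals that this semantics should serve.

How far can such an analysis be automated? HybCore contains ordinary while-programs, so nothing can be expected in general. But typical hybrid programs look nothing like Turing machines. The bouncing ball and the cruise controller of [8] each consist of one loop, linear differential equations, and one linear test. The discrete-time prototype of such programs is the *bimodal system*

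$$
x_{n+1}=\begin{cases}A_+x_n&\text{if } c\cdot x_n\ge 0,\\ A_-x_n&\text{if } c\cdot x_n<0.\end{cases}\tag{1}
$$

Without the test, stability is a condition on eigenvalues and is easy to decide. Blondel and Tsitsiklis proved that with the test it is NP-hard [4], and posed its decidability as an open problem [5]. To our knowledge the problem has remained open.

***Contributions and overview.*** We prove that stability of (1) is undecidable. This holds in a fixed dimension, for systems whose right-hand side is continuous, and with $A_+$ and $A_-$ differing in a single row. It also holds with a gap: the systems we construct are either exponentially stable or have an exponentially growing trajectory (Theorem 3.5). Hence all the usual notions of stability are undecidable at once.

The switch in these systems is the function $\max(0,-)$, which is also what a ball computes when it is launched from the ground: its flight time is proportional to the positive part of its velocity. Thus Zeno behaviour is undecidable already for a bouncing ball with a linear law of restitution that has finite memory (Corollary 6.2).

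We first simulate Turing machines by networks with many switches (Section 4), and then fold such a network into one scalar recurrence (Section 5). The second step has three obstacles to overcome.

- A recurrence is invariant under time shifts, so the influence of one term on another depends only on their distance. We place the units of the network at times whose differences are all distinct.
- Stability concerns *all* initial states, so we cannot rely on a correctly initialised clock. We make many copies of each unit and penalise all unintended distances. Every solution that fails to decay then falls *exactly* into the intended pattern.
- Distances do not distinguish a pattern from its mirror image, and the mirror image runs the *transposed* network. We arrange for that network to die out.

***Related work.*** Undecidability of stability is known for planar piecewise affine maps [2] and for saturated linear systems [3]. In both cases the number of pieces or saturations grows with the machine being simulated. Recent results cover model predictive control [14] and polynomial vector fields [13, 17], and do not address systems with a single switch.

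Section 4 adapts known ideas to homogeneous maps of fixed size. The encoding of stacks by real numbers goes back to [12, 16, 19], and the use of Hooper's theorem to handle arbitrary initial states is due to [2, 3]. Passing the units of a network one by one through a delay line is an idea of Siegelmann, Horne and Giles [18], who use several nonlinear units and a prepared initial state. Sets with distinct differences were used by Babai and Sós [1] to embed arbitrary graphs in translation-invariant ones. The self-synchronisation argument of Section 5 is, as far as we know, new.

The link between Zeno behaviour and asymptotic stability is familiar for homogeneous systems [6], and Proposition 3.4 is an elementary instance of it. Lyapunov methods for Zeno behaviour continue to be developed [15]. Corollary 6.3 gives a limit on what semialgebraic certificates can achieve.

## 2 Preliminaries and Notation

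We write $r^+=\max(0,r)$ and apply this operation to vectors coordinatewise. The non-negative reals are denoted by $\mathbb R_+$. Norms and distances refer to the maximum norm. A sequence $(x_k)$ of numbers or vectors *dies* if it is eventually zero, and *explodes* if $\limsup_k\|x_k\|^{1/k}>1$.

We need only the following part of the duration semantics of HybCore [8, Section 4].

- The statement $x:=t.\,v\ \&\ w$ follows the trajectory $t\mapsto v$ while the test $w$ holds. If $w$ holds throughout $[0,\delta]$ and fails at times arbitrarily close above $\delta$, the statement takes time $\delta$ and returns the value of $v$ at $\delta$.
- Assignments take no time, and durations add up under sequential composition.
- A loop with infinitely many iterations, of durations $\delta_0,\delta_1,\dots$, has duration $\sum_i\delta_i\in[0,\infty]$.

A run with infinitely many iterations and finite duration is called *Zeno*. By the adequacy theorem of [8, Section 5], these durations agree with the denotational ones.

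A *configuration* of a deterministic Turing machine consists of any control state and any contents of the two-way infinite tape. It is *finite* if almost all cells are blank. The machine is *mortal* if it halts from every configuration, finite or not.

**Theorem 2.1** (Hooper [10]; see also [11]). *The set of mortal Turing machines is $\Sigma^0_1$-complete.*

A *network* is a rational $N\times N$ matrix $W$ with zero diagonal. Its *orbits* are the sequences given by $x_0\in\mathbb R_+^N$ and $x_{k+1}=(Wx_k)^+$. A network is *mortal* if all its orbits die.

## 3 A Bouncing Ball with Memory

**Definition 3.1** (Rectified recurrence). For $a\in\mathbb Q^d$, the *rectified recurrence* with coefficients $a$ is

$$
u_n=(a_1u_{n-1}+\dots+a_du_{n-d})^+\qquad(n\ge0).\tag{2}
$$

A *solution* is determined by its *initial state* $(u_{-1},\dots,u_{-d})\in\mathbb R^d$.

The state evolves under the map

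$$G_a(x)=\bigl((a\cdot x)^+,x_1,\dots,x_{d-1}\bigr),$$

which is Lipschitz and positively homogeneous. It is the instance of (1) in which $c=a$, the matrix $A_-$ is the shift, and $A_+$ is the shift with its first row replaced by $a$.

To write (2) as a hybrid program, let $\mathit{ball}(h,v,t)=\langle h+vt-t^2,\ v-2t\rangle$. This is the solution of the equations of free fall $\dot h=v$, $\dot v=-2$. The program $\mathsf{Ball}_a$, with real inputs $x_1,\dots,x_d$, is:

```
while true {
    v := a_1*x_1 + ... + a_d*x_d ;
    <h, v'> := t. ball(0, v, t) & h >= 0 ;
    <x_1, ..., x_d> := <(v - v')/2, x_1, ..., x_{d-1}>
}
```

It has one differential equation, one guard, and linear assignments.

**Example 3.2.** For $d=1$ and $a_1=1/2$ we get the ordinary bouncing ball, which loses half its speed at every impact. For $a=(1,-1)$, the linear recurrence $u_n=u_{n-1}-u_{n-2}$ oscillates forever, whereas every solution of the rectified one dies. Indeed, $u_n\le u_{n-1}$ for $n\ge2$, which forces $u_{n+1}=0$.

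**Lemma 3.3.** *Let $u$ be the solution of (2) with initial state $x$. On input $x$, the $n$-th iteration of $\mathsf{Ball}_a$ lasts $u_n$. Hence the program has duration $D_a(x)=\sum_{n\ge0}u_n$.*

*Proof.* If $v>0$, the guard holds exactly on $[0,v]$, and $v'=-v$. If $v\le0$, it holds only at time $0$, and $v'=v$. In both cases the flight lasts $v^+=(v-v')/2$. So one iteration takes time $(a\cdot x)^+$ and replaces $x$ by $G_a(x)$. ∎

For these programs, Zeno behaviour and the various forms of stability coincide.

**Proposition 3.4.** *The following are equivalent.*

1. *Every solution of (2) tends to $0$.*
2. *There are $C$ and $\lambda<1$ with $\|G_a^n(x)\|\le C\lambda^n\|x\|$ for all $x$ and $n$.*
3. *There is $n\ge1$ with $\|G_a^n(x)\|\le\|x\|/2$ for all $x$.*
4. *The duration $D_a\colon\mathbb R^d\to[0,\infty]$ is continuous.*
5. *$\mathsf{Ball}_a$ is Zeno on every input.*

*Proof.* Assume the first clause. Every point of the unit sphere has a neighbourhood that some iterate of $G_a$ maps into the ball of radius $1/2$. By compactness and homogeneity, there is $m$ such that the norm of every state is at least halved after some number of steps between $1$ and $m$. If $b\ge1$ is a Lipschitz constant for $G_a$, then $\|G_a^n(x)\|\le b^m2^{-\lfloor n/m\rfloor}\|x\|$. This is the second clause. The second clause implies the third, and the third implies the first.

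Under the second clause, the series for $D_a$ converges uniformly on bounded sets, so $D_a$ is continuous. If $D_a$ is continuous, it is finite near $0$ because $D_a(0)=0$, and then finite everywhere by homogeneity. Finally, a summable solution tends to $0$. ∎

We call $a$ *stable* if these conditions hold. Our main result is the following.

**Theorem 3.5** (Main theorem). *There are a number $d$ and an algorithm that assigns to every Turing machine $\mathcal M$ a vector $a\in\mathbb Q^d$ such that:*

1. *if $\mathcal M$ is mortal, then $a$ is stable;*
2. *every configuration $c$ of $\mathcal M$ determines a solution of (2), which dies if $\mathcal M$ halts from $c$ and explodes otherwise. If $c$ is finite, the initial state of this solution is rational and computable from $c$.*

In particular, if $\mathcal M$ is not mortal then some solution explodes. The next two sections provide the two halves of the proof.

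## 4 From Machines to Networks

**Theorem 4.1.** *There are positive integers $N,w$ and an algorithm that assigns to every Turing machine $\mathcal M$ an $N\times N$ network $W$, with entries in $[-w,w]$, such that:*

1. *the transposed network $W^{\mathsf T}$ is mortal;*
2. *if $\mathcal M$ is mortal, so is $W$;*
3. *every configuration $c$ determines an orbit of $W$, which dies if $\mathcal M$ halts from $c$ and explodes otherwise. If $c$ is finite, its starting point is rational and computable from $c$.*

We obtain the theorem from three lemmas. In order to keep $N$ and $w$ independent of $\mathcal M$, we begin with a fixed interpreter.

A *stack machine* has a finite control and finitely many stacks, each holding an infinite binary word. Depending on its control state and the top bits of all stacks, it either halts or takes a step. In a step it changes state, and on each stack it pops a bit, pushes a bit, or does nothing. There is one exceptional state, $\mathsf{load}$, in which the machine overwrites its first stack with a word $\omega$, the *program*, and moves on. The program is a parameter of the machine.

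**Lemma 4.2.** *There is a stack machine $\mathcal U$ such that for every Turing machine $\mathcal M$ one can compute an ultimately periodic program $\omega$ and a number $\ell\ge 1$ with the following properties.*

1. *Started in $\mathsf{load}$ with arbitrary stacks, $\mathcal U$ halts or is back in $\mathsf{load}$ after at most $\ell$ steps.*
2. *If some run of $\mathcal U$ visits $\mathsf{load}$ infinitely often, then $\mathcal M$ is not mortal.*
3. *Every configuration $c$ of $\mathcal M$ determines a configuration $\hat c$ of $\mathcal U$ in state $\mathsf{load}$, from which $\mathcal U$ halts iff $\mathcal M$ halts from $c$. If $c$ is finite, the stacks of $\hat c$ are ultimately periodic and computable from $c$.*

*Proof.* Encode the states and tape symbols of $\mathcal M$ by distinct binary blocks of equal length. Represent a configuration by two infinite words. The left word lists the cells to the left of the head, moving outwards. The right word lists the state, the scanned cell, and the cells to its right.

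A step of $\mathcal M$ inspects the first block of the left word and the first two blocks of the right word, and replaces these prefixes by others made of whole blocks. Thus $\mathcal M$ is given by a finite list of prefix-rewriting rules, at most one of which applies to any pair of words. Suppose that some pair of arbitrary binary words can be rewritten forever. Then every block that is ever inspected is a legal code. Replacing all other blocks by blanks gives a configuration from which $\mathcal M$ does not halt.

Let $\omega$ be the list of rules in a self-delimiting notation, followed by zeros. The machine $\mathcal U$ keeps the two words on two stacks. After $\mathsf{load}$, it goes through the list and compares each left-hand side with the tops of these stacks. It uses a work stack, above a marker that it has pushed itself, to undo unsuccessful comparisons. It applies the matching rule and returns to $\mathsf{load}$, or halts if no rule matches. The time this takes is bounded by a computable function of the length of the list. All three clauses follow. ∎

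A *box system* consists of pairwise disjoint closed rational boxes $E_1,\dots,E_s\subseteq[0,1]^m$ and rational affine maps $f_i\colon\mathbb R^m\to\mathbb R^m$ with $f_i(E_i)\subseteq[0,1]^m$. It defines a map $f$ on $E=\bigcup_iE_i$, equal to $f_i$ on $E_i$. By $E_i^\eta$ we denote the box $E_i$ shrunk by $\eta$ on every side.

**Lemma 4.3.** *There are fixed boxes $E_i$ and a fixed rational $\eta>0$ such that for every Turing machine $\mathcal M$ one can compute a box system on these boxes, with all coefficients of the $f_i$ in $[-5,5]$, and with the following properties.*

1. *If $\mathcal M$ is mortal, every orbit of $f$ leaves $E$.*
2. *Every configuration $c$ determines a point $y_c\in[0,1]^m$, rational and computable if $c$ is finite. Its orbit leaves $E$ if $\mathcal M$ halts from $c$, and otherwise stays in $\bigcup_iE_i^\eta$ forever.*

*Proof.* We use one coordinate for the control state of $\mathcal U$, one for each stack, and one for a timer. Assign to the control states $q$ disjoint closed rational intervals $J_q\subseteq[0,1]$ of positive length. Let $I_0=[\frac15,\frac25]$ and $I_1=[\frac35,\frac45]$, and encode an infinite word $\xi$ by

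$$\mathrm{val}(\xi)=\sum_{i\ge1}(2\xi_i+1)5^{-i}\in[\tfrac14,\tfrac34].$$

This number lies in $I_{\xi_1}$, at distance at least $1/20$ from its endpoints.

For every state $q$ and top bits $b_1,b_2,\dots$ on which $\mathcal U$ does not halt, take the box $J_q\times I_{b_1}\times I_{b_2}\times\dots\times[0,\frac12]$. Its affine map acts as follows.

- The control coordinate becomes the midpoint of the interval of the next state.
- Popping $b$ is $y\mapsto5y-(2b+1)$, pushing $b$ is $y\mapsto(y+2b+1)/5$, and loading is $y\mapsto\mathrm{val}(\omega)$.
- The timer is set to $1/8$ if $q=\mathsf{load}$, and is increased by $1/(4\ell)$ otherwise.

For the first clause, define $\mathrm{word}(y)$ for $y\in[0,1]$ corecursively. It is $b$ followed by $\mathrm{word}(5y-2b-1)$ if $y\in I_b$, and it is all zeros if $y\notin I_0\cup I_1$. This decoding turns the three affine operations into the corresponding stack operations. So an orbit that stays in $E$ decodes to an infinite run of $\mathcal U$. The timer never exceeds $1/2$, so this run visits $\mathsf{load}$ infinitely often. By Lemma 4.2, $\mathcal M$ is not mortal.

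For the second clause, let $y_c$ encode $\hat c$, with the control coordinate at the midpoint of its interval and the timer at $1/8$. The orbit of $y_c$ follows the run of $\mathcal U$ and leaves $E$ when that run halts. Until then, the timer stays in $[\frac18,\frac38]$ by Lemma 4.2. It therefore suffices to take $\eta\le1/20$ smaller than half the length of every $J_q$. ∎

Next we turn the box system into a total, continuous and homogeneous map. We add a scale $p$ and an error signal $e$.

**Lemma 4.4.** *For every Turing machine $\mathcal M$ one can compute a map $F\colon\mathbb R_+^{m+2}\to\mathbb R_+^{m+2}$, given by an expression in rational linear forms, $\min$ and $\max$, with the following properties.*

1. *The shape of the expression is fixed, and its constants are bounded independently of $\mathcal M$.*
2. *If $\mathcal M$ is mortal, every orbit of $F$ dies.*
3. *The orbit of $(1,0,y_c)$ dies if $\mathcal M$ halts from $c$. Otherwise its first coordinate is always $1$.*

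*Proof.* For a box $X=\prod_k[l_k,h_k]$, put

$$\Delta_X(p,x)=\max\bigl(0,\ \max_k(l_kp-x_k),\ \max_k(x_k-h_kp)\bigr).$$

For $p>0$ this equals $p\cdot\mathrm{dist}(x/p,X)$. Let $\hat f_i$ be the linear map with $\hat f_i(p,x)=p\,f_i(x/p)$ for $p>0$, and write $\hat f_{i,k}$ for its $k$-th component. Fix an integer $C$ with $C\eta\ge2$ and $C\cdot\mathrm{dist}(E_i,E_j)\ge1+5(m+1)$ for all $i\ne j$. Define $F(p,e,x)=(p',e',x')$ by

$$
\begin{aligned}
p'&=\min\bigl(p,\ (2p-e)^+\bigr),\\
e'&=\min\bigl(2p,\ 2e+C\min_i\Delta_{E_i^\eta}(p,x)\bigr),\\
x'_k&=\min\Bigl(p,\ \bigl(\min_i\,(\hat f_{i,k}(p,x)+C\Delta_{E_i}(p,x))\bigr)^+\Bigr).
\end{aligned}
$$

The first clause is clear. For the others we distinguish three cases.

- If $p=0$, then $F(p,e,x)=0$.
- If $p>0$, and either $e>p$ or $x/p\notin E$, then $e'=2p\ge2p'$. One step later the scale is $0$, so the orbit dies.
- If $p>0$, $e\le p$ and $x/p\in E_i$, then $p'=p$. By the choice of $C$, the inner minimum for $x'_k$ is attained at $i$, so $x'/p=f(x/p)$.

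Hence, along an orbit that does not die, $p$ is a positive constant and $x/p$ is an orbit of $f$ that stays in $E$. Conversely, if the orbit of $y_c$ stays in $\bigcup_iE_i^\eta$, then $F^k(1,0,y_c)=(1,0,f^k(y_c))$ for all $k$. Now apply Lemma 4.3. ∎

*Proof (Theorem 4.1).* We have $\min(r,r')=r-(r-r')^+$ and $\max(r,r')=r+(r'-r)^+$, and every intermediate value $r$ can be stored as the pair $r^+,(-r)^+$. So $F$ is a composite of $h\ge2$ maps of the form $z\mapsto(V_iz)^+$ between non-negative orthants. The number $h$ and the sizes of the rational matrices $V_i$ are fixed, and their entries are bounded independently of $\mathcal M$.

Arrange these matrices in a block-cyclic matrix $V$, in which $V_i$ leads from the $i$-th group of coordinates to the next and the last leads back to the first. Then $V$ has zero diagonal. An orbit of $V$ consists of $h$ independent threads. Each thread reaches the first group within $h$ steps, and from then on iterates $F$ once every $h$ steps.

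Passing from $V$ to $2V$ multiplies the $k$-th point of an orbit by $2^k$. By Lemma 4.4, the network $2V$ satisfies the second and third clauses of the theorem. For the third, place $(1,0,y_c)$ in the first group and zeros elsewhere.

It remains to secure the first clause. Let $2V$ have size $N_0$ and entries bounded in absolute value by an integer $b$, both independent of $\mathcal M$. With $\mathbf 1$ the column vector of ones, put

$$W=\begin{pmatrix}2V&\mathbf 1\\-N_0b^2\,\mathbf 1^{\mathsf T}&0\end{pmatrix}.$$

Under $W$, the new coordinate is zero after one step and remains so. From then on $W$ behaves like $2V$, so the second and third clauses are preserved.

Under $W^{\mathsf T}$, a state $(x,\kappa)$ moves to

$$x'=(2V^{\mathsf T}x-N_0b^2\kappa\,\mathbf 1)^+,\qquad \kappa'=\textstyle\sum_ix_i.$$

Every entry of $x'$ is at most $b\kappa'$, so every entry of $2V^{\mathsf T}x'$ is at most $N_0b^2\kappa'$. Hence $x''=0$, and one step later the whole state is zero. ∎

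## 5 Folding a Network into One Switch

In this section all intervals are intervals of integers. Given a period $T$, we say that a solution $u$ of (2) *follows* an orbit $(x_k)$ of a network if, for some integer $t$,

$$\max\{u_n\mid t+kT\le n<t+(k+1)T\}=\|x_k\|\qquad\text{for all }k\ge0.$$

In that case $u$ dies if the orbit dies, and explodes if the orbit explodes.

**Theorem 5.1** (Folding). *For all positive integers $N,w$ there are numbers $d,T$ and an algorithm that assigns to every $N\times N$ network $W$ with entries in $[-w,w]$ a vector $a\in\mathbb Q^d$ such that:*

1. *every orbit $(x_k)$ of $W$ is followed by a solution of (2), whose initial state consists of zeros and entries of $x_0$ in fixed positions;*
2. *every solution of (2) either tends to $0$ or follows an orbit of $W$ or of $W^{\mathsf T}$.*

We describe the construction first and then prove the theorem by a sequence of lemmas. Put

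$$\gamma=2Nw,\qquad R=12w\gamma^3,\qquad P=N^2Rw,\qquad \varepsilon=\frac1{4\gamma^3P},\qquad K=\frac P\varepsilon.$$

Each of the $N$ units of the network gets $R$ copies. Index the copies by $j=1,\dots,NR$, and let $\pi(j)$ be the unit of which $j$ is a copy. Copy $j$ is placed at offset $s_j=4^j$. Let

$$S=\{s_1,\dots,s_{NR}\},\qquad\sigma=4^{NR},\qquad T=3\sigma,\qquad d=5\sigma.$$

Note that $S-S\subseteq(-\sigma,\sigma)$ and $T+(S-S)\subseteq(2\sigma,4\sigma)$.

By uniqueness of base-$4$ expansions, a sum of at most three elements of $S$ determines its summands as a multiset. In particular, a non-zero element of $S-S$ equals $s_j-s_{j'}$ for exactly one pair $(j,j')$. For a *lag* $i\in[1,d]$, define

$$
a_i=\begin{cases}
W_{\pi(j)\pi(j')}/R&\text{if } i=T+s_j-s_{j'},\\
0&\text{if } i\in S-S,\\
-K&\text{otherwise.}
\end{cases}
$$

The first case is unambiguous for $i=T$ too, since $W$ has zero diagonal. Lags falling under the third case are called *forbidden*. Positive coefficients occur only at lags in $(2\sigma,4\sigma)$. Each of them is at most $w/R$, and their sum is at most $(NR)^2w/R=P$.

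**Lemma 5.2.**

1. *If $n-s\in S-S$ for three distinct $s\in S$, then $n\in S$. The same holds with $\sigma-S$ in place of $S$.*
2. *A set of at least three integers, all of whose differences lie in $S-S$, is contained in a translate of $S$ or of $\sigma-S$.*

*Proof.* For the first clause, suppose $n\notin S$ and fix a representation $n=s_\alpha+s_i-s_j$. Consider any representation $n=s_\beta+s_k-s_l$. Then $l\ne\beta$, since $n\notin S$. The multisets $\{\beta,k,j\}$ and $\{\alpha,i,l\}$ coincide, so $\beta\in\{\alpha,i\}$. Thus at most two $s\in S$ satisfy $n-s\in S-S$. The statement for $\sigma-S$ follows by reflection, as $S-S$ is symmetric.

For the second clause, take three distinct elements $x,y,z$ of the set, and write

$$y-x=s_j-s_i,\qquad z-y=s_l-s_k,\qquad z-x=s_\beta-s_\alpha,$$

where $i\ne j$ and $k\ne l$. The multisets $\{j,l,\alpha\}$ and $\{i,k,\beta\}$ coincide. If $j\ne k$ and $l\ne i$, then $j$ and $l$ must both be matched with the single element $\beta$, which is impossible. If $j=k$, then $x,y,z$ are a translate of $s_i,s_j,s_l$. If $l=i$, they are a translate of $-s_j,-s_i,-s_k$. By the first clause, every further element lies in the same translate of $S$ or of $\sigma-S$. ∎

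**Definition 5.3** (Frames). Write $s_j^+=s_j$ and $s_j^-=\sigma-s_j$ (here $+$ is just a label), and let $W^{(+)}=W$ and $W^{(-)}=W^{\mathsf T}$. A *frame* is given by an integer $t$ and a sign $\pm$. Its $k$-th *layer* and $k$-th *block* are

$$L_k=\{t+kT+s_j^\pm\mid 1\le j\le NR\},\qquad B_k=[t+kT-\sigma,\ t+kT+2\sigma).$$

The blocks partition the integers, and $L_k\subseteq[t+kT,\,t+kT+\sigma]\subseteq B_k$.

Given a solution $u$, the block $B_k$ is *clean* if $u$ is non-negative on $L_k$ and zero on $B_k\setminus L_k$. The layer $L_k$ *carries* $x\in\mathbb R_+^N$ if $u$ has the value $x_{\pi(j)}$ at its $j$-th point, for every $j$.

**Lemma 5.4.** *In every frame:*

1. *if $m\in L_k$ and $2\sigma<n-m<4\sigma$, then $n\in B_{k+1}$;*
2. *if $n\in B_{k+1}\setminus L_{k+1}$, then $n-m$ is a forbidden lag for all but at most two $m\in L_k$;*
3. *if $n\in B_{k+1}$, then $[n-d,n]\subseteq B_{k-1}\cup B_k\cup B_{k+1}$.*

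*Proof.* The first and third clauses are immediate from the definitions. In the second, $\sigma\le n-m<5\sigma$ for all $m\in L_k$. So if $n-m$ is not forbidden, then $(n-T)-m\in S-S$. If this held for three points $m$, Lemma 5.2 would give $n-T\in L_k$, that is, $n\in L_{k+1}$. ∎

The next lemma shows that the intended pattern, once reached, persists and runs the network.

**Lemma 5.5** (Simulation). *Let $u$ be a solution, and suppose that $B_{k+1}$ consists of non-negative times, so that (2) holds on it.*

1. *If $B_{k-1}$, $B_k$ and $B_{k+1}$ are clean, then $L_{k+1}$ carries $(W^{(\pm)}\bar x)^+$, where $\bar x_i$ is the mean of $u$ over the $R$ copies of unit $i$ in $L_k$.*
2. *If $B_{k-1}$ and $B_k$ are clean and $L_k$ carries a vector $x$, then $B_{k+1}$ is clean.*

*Consequently, under the hypothesis of the second clause, $u$ follows the orbit of $x$ under $W^{(\pm)}$.*

*Proof.* Let $n$ be the $j$-th point of $L_{k+1}$. Under the hypothesis of the first clause, only points of layers contribute to (2) at $n$. The points of $L_{k-1}$ are at lags greater than $5\sigma=d$. Earlier points of $L_{k+1}$ are at lags in $S-S$, which have coefficient $0$. The $j'$-th point of $L_k$ is at lag $T+s^\pm_j-s^\pm_{j'}$, which has coefficient $W^{(\pm)}_{\pi(j)\pi(j')}/R$. Summing over $j'$ gives the first clause.

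For the second clause, we show $u_n=0$ for $n\in B_{k+1}\setminus L_{k+1}$ by induction on $n$. All non-zero terms in the window $[n-d,n)$ lie on layers. By Lemma 5.4(1), only those on $L_k$ can have a positive coefficient. Their total contribution is at most $NR\cdot(w/R)\|x\|=Nw\|x\|$. On the other hand, at least $R\ge3$ points of $L_k$ have the value $\|x\|$. By Lemma 5.4(2), one of them contributes $-K\|x\|$. Since $K\ge Nw$, we get $u_n=0$.

Applying the two clauses alternately shows that all later blocks are clean, and that their layers carry the successive points of the orbit of $x$. ∎

We now come to the central step. Since every positive coefficient is small, a term can be comparable to its largest predecessors only if many sizeable terms support it. Forbidden lags then force these terms into one frame.

**Lemma 5.6** (Synchronisation). *Let $u$ be a solution, let $n\ge21\sigma$, and put $\mu=\max\{u_m\mid n-21\sigma\le m<n\}$. If $u_n>\mu/2$, then some frame has three consecutive clean blocks, all consisting of non-negative times.*

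*Proof.* All terms under consideration are non-negative. Also $\mu>0$, for otherwise $u_n=0$. Let $H=[n-16\sigma,n]$, and call $m\in H$ *large* if $u_m>\varepsilon\mu$.

For $m'\in H$, all terms on the right-hand side of (2) at $m'$ are at most $\mu$, so the positive coefficients contribute at most $P\mu$. Since $K\varepsilon=P$, we obtain:

$$\text{if $m$ is large, $m'\in H$, and $m'-m$ is a forbidden lag, then $u_{m'}=0$.}\tag{3}$$

For $m\in H$, let $Z(m)=(m-4\sigma,\ m-2\sigma)$, and let $X(m)$ be the set of large times in $Z(m)$.

*Claim.* Suppose that $Z(m)\subseteq H$ and $u_m\ge\theta\mu$, where $\theta\ge1/(2\gamma^3)$. Then $X(m)$ has at least three elements, it is contained in a layer of some frame, and it contains a time at which $u\ge\theta\mu/\gamma$.

All positive contributions to $u_m$ come from $Z(m)$. Times that are not large contribute at most $P\varepsilon\mu=\mu/(4\gamma^3)\le\theta\mu/2$ in total. Hence

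$$\frac wR\sum_{m'\in X(m)}u_{m'}\ \ge\ \frac{\theta\mu}2.\tag{4}$$

Each summand is at most $\mu$, so $|X(m)|\ge R\theta/(2w)\ge3$. Two elements of $X(m)$ are less than $2\sigma$ apart, and by (3) their distance is not forbidden. It therefore lies in $S-S$. By Lemma 5.2(2), $X(m)$ is contained in a layer. In particular $|X(m)|\le NR$, so by (4) some summand is at least $\theta\mu/(2Nw)=\theta\mu/\gamma$. This proves the claim.

Starting from $n_0=n$ and $\theta=1/2$, the claim lets us choose successively

$$n_{i+1}\in X(n_i)\quad\text{with}\quad u_{n_{i+1}}\ge\frac{\mu}{2\gamma^{i+1}}\qquad(i=0,1,2).$$

It also applies to $n_3$. The required inclusions $Z(n_i)\subseteq H$ hold because $n_i\ge n-4i\sigma$. Choose a frame with $X(n_3)\subseteq L_0$. We show by induction that $X(n_{3-k})\subseteq L_k$ for $k=0,1,2,3$.

Suppose this holds for some $k\le2$. Then $L_k$ contains three large times. By Lemma 5.4(2) and (3),

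$$u\ \text{vanishes on}\ (B_{k+1}\setminus L_{k+1})\cap H.\tag{5}$$

Since $Z(n_{3-k})$ meets $L_k$, Lemma 5.4(1) puts $n_{3-k}$ in $B_{k+1}$. This time is large, so by (5) it lies in $L_{k+1}$. It belongs to $X(n_{2-k})$, and the other elements of that set are less than $\sigma$ away from it. They therefore lie in $B_{k+1}$, and by (5) in $L_{k+1}$. This completes the induction.

Finally, $B_1\cup B_2\cup B_3\subseteq H$. Indeed, $B_1$ begins after $L_0$, which meets $H$. And since $n_1\in L_3$, the block $B_3$ ends before $n_1+2\sigma<n$. By (5), all three blocks are clean. ∎

*Proof (Theorem 5.1).* For the first clause, take the frame with sign $+$ and $t=-2\sigma$, so that $B_1$ begins at time $0$. Let $L_0$ carry $x_0$, and let $u$ be zero at all other negative times. By Lemma 5.5, the resulting solution follows the orbit of $x_0$.

For the second clause, let $u$ be any solution, and let $\mu_n$ be the maximum of the $21\sigma$ terms preceding $u_n$. Suppose that $u_n\le\mu_n/2$ for all $n\ge21\sigma$. Then $\mu_n$ is non-increasing and $\mu_{n+21\sigma}\le\mu_n/2$ for these $n$, so $u$ tends to $0$.

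Otherwise, Lemma 5.6 provides three consecutive clean blocks. By Lemma 5.5(1), the layer of the third block carries a vector. By the last assertion of that lemma, $u$ follows an orbit of $W$ or of $W^{\mathsf T}$. ∎

## 6 Undecidability of Stability and Zeno Behaviour

We can now prove the main theorem.

*Proof (Theorem 3.5).* Given $\mathcal M$, compute $W$ by Theorem 4.1 and then $a$ by Theorem 5.1. The order $d$ depends only on $N$ and $w$, so it is independent of $\mathcal M$.

If $\mathcal M$ is mortal, both $W$ and $W^{\mathsf T}$ are mortal. By Theorem 5.1(2), every solution tends to $0$, so $a$ is stable. For a configuration $c$, take the solution that Theorem 5.1(1) provides for the orbit in Theorem 4.1(3). It dies or explodes together with that orbit, and its initial state is rational and computable when $c$ is finite. ∎

The first consequence answers the question of Blondel and Tsitsiklis. From now on $d$ is as in Theorem 3.5.

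**Corollary 6.1** (Bimodal systems). *In every fixed dimension at least $d$, global asymptotic stability of (1) is undecidable. It is $\Sigma^0_1$-complete already for the continuous systems $G_a$. Moreover, every property that holds for exponentially stable systems and fails in the presence of an exploding trajectory is undecidable for these systems. Examples are Lyapunov stability and boundedness of all trajectories.*

*Proof.* By Theorem 3.5, the system $G_a$ is exponentially stable if $\mathcal M$ is mortal, and has an exploding trajectory if not. Theorem 2.1 gives $\Sigma^0_1$-hardness of every such property. Larger dimensions are obtained by padding $a$ with zeros.

By Proposition 3.4, global asymptotic stability of $G_a$ is equivalent to the third clause of that proposition. For each $n$, the clause is a sentence of linear real arithmetic and hence decidable. So stability is in $\Sigma^0_1$. ∎

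**Corollary 6.2** (Bouncing balls).

1. *It is $\Sigma^0_1$-complete to decide, given $a\in\mathbb Q^d$, whether $\mathsf{Ball}_a$ is Zeno on every input. The same holds for deciding whether its duration depends continuously on the input.*
2. *There is a single $a\in\mathbb Q^d$ for which it is undecidable whether $\mathsf{Ball}_a$ is Zeno on a given rational input.*

*Proof.* The first clause follows from Corollary 6.1 and Proposition 3.4. For the second, apply Theorem 3.5(2) to a machine whose halting problem on finite configurations is undecidable. By Lemma 3.3, a solution that dies gives a finite duration, and one that explodes gives an infinite duration. ∎

**Remark.** Some flights of $\mathsf{Ball}_a$ take no time. One may prefer to reserve the word "Zeno" for loops in which every iteration makes progress. It then suffices to append $\mathit{wait}(s);\ s:=s/2$ to the loop body, starting with $s=1$. This adds $2$ to the duration, and Corollary 6.2 is unaffected.

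Lastly we turn to certificates. A *Lyapunov function* for $a$ is a continuous map $\Phi\colon\mathbb R^d\to\mathbb R_+$ with $\Phi(0)=0$, $\Phi(x)\ge\|x\|$, and $\Phi(G_a(x))<\Phi(x)$ for $x\ne0$. As usual, its existence implies stability. We say that $\Phi$ has *complexity at most $s$* if its graph is a Boolean combination of at most $s$ real polynomial inequalities of degree at most $s$.

**Corollary 6.3** (Certificates). *Every stable $a\in\mathbb Q^d$ has a piecewise linear Lyapunov function. However, there is no computable function $\beta$ such that every stable $a$ has a Lyapunov function of complexity at most $\beta(a)$. Furthermore, no sound proof system with decidable proofs establishes the instability of every unstable $a$.*

*Proof.* With $n$ as in the third clause of Proposition 3.4, the map $x\mapsto\sum_{k<n}\|G_a^k(x)\|$ is a piecewise linear Lyapunov function. For given $a$ and $s$, the existence of a Lyapunov function of complexity at most $s$ is a first-order sentence over the real field, and is decidable by Tarski's theorem. A computable $\beta$ would therefore make stability decidable. So would a proof system of the stated kind, because stability is semi-decidable. ∎

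## 7 Conclusions and Further Work

A single linear test is enough to make the long-run behaviour of a linear loop undecidable. For HybCore, this means that finiteness and continuity of the duration semantics are undecidable for a program that differs from the standard bouncing ball only by a linear memory. A type system that admitted exactly the programs with continuous durations could thus not have decidable type checking, even on this fragment. Sound but incomplete disciplines are the most that a topological treatment of the language can offer in this respect.

The order $d$ produced by our construction is enormous, and we have made no attempt to reduce it. The least order at which stability of (2) becomes undecidable is unknown, and decision procedures for small orders would be of practical use.

Two neighbouring problems are not settled by our results. The first concerns bimodal *differential equations*, in which the hyperplane separates two linear vector fields and there are no assignments at all. Our recurrence uses exact delays, which assignments provide but finite-dimensional flows do not. The second is stability under *arbitrary* switching between linear maps, also posed in [5], which corresponds to replacing the test by non-deterministic choice. There the switch can no longer be used to suppress unintended patterns, so a different mechanism would be needed.
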